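# Fluctuations of the number of real roots of random polynomials with general coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a general method for finding the limit law of the number of real roots of $\sum\xi_j\phi_j$ with non-Gaussian, possibly discrete, coefficients. For trigonometric polynomials we prove the central limit theorem under a finite fourth moment, show that this moment is necessary for fluctuations of order $\sqrt n$, and obtain stable limits for heavier tails. For Weyl and elliptic polynomials we prove the central limit theorem under $2+\varepsilon$ moments. We also treat cosine polynomials, and orthogonal polynomials in the bulk. No symmetry, Cramér or Diophantine condition is used.

## 1. Introduction

Nguyen and Vu [NV1] proved that local statistics of roots are universal for coefficients with $2+\varepsilon$ moments. This determines the mean number of real roots. For the ensembles considered here it does not determine the fluctuations, because the local errors add up to much more than the standard deviation. The best previous results on fluctuations are as follows.

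* For **Gaussian** coefficients, the central limit theorem (CLT) is known for trigonometric [GW], cosine [ADL], elliptic [D], Weyl [DV] and orthogonal [DNNP] polynomials.
* For **general** coefficients, it was long known only for Kac-type polynomials [M, NV2]. In 2026 Aguirre and H. Nguyen [AN] proved it for Weyl polynomials with i.i.d. symmetric subgaussian coefficients, and without symmetry on the half-line.
* For **non-Gaussian trigonometric** polynomials, the variance is known under a Doeblin condition [BCP], and under a sufficiently high moment [DNN]. Angst and Poly [AP] proved limit theorems for smooth functionals, which do not include the root count.

Conjecture 1.2 of [AN] asserts the CLT in all these ensembles for subgaussian coefficients, and its authors suggest that $2+\varepsilon$ moments might suffice.

### 1.1 Results

Call a random vector *$p$-standard* if its entries are independent and real, with mean $0$, variance $1$ and uniformly bounded $p$-th absolute moments. Throughout, $p>2$ and $g$ is a standard Gaussian vector. Roots may be counted with or without multiplicity. The zero function has no roots.

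**Theorem 1.** *Let $\xi_j,\xi_j'$ be i.i.d. copies of $\xi$, where $\mathbb E\xi=0$, $\mathbb E\xi^2=1$ and $\mathbb E|\xi|^p<\infty$ for some $p>2$. Let $N_n$ be the number of roots of $\sum_{j=1}^n(\xi_j\cos jx+\xi'_j\sin jx)$ in $[0,2\pi)$.*

*(a) If $\mathbb E\xi^4<\infty$, then*
$$\frac{\operatorname{Var}N_n}{n}\to c_\xi:=c_G+\tfrac2{15}(\mathbb E\xi^4-3)>0,\qquad \frac{N_n-2n/\sqrt3}{\sqrt n}\Rightarrow\mathcal N(0,c_\xi),$$
*where $c_G\approx0.558$ is the Gaussian variance constant of [GW].*

*(b) If $\mathbb E\xi^4=\infty$, then $(N_n-a_n)/\sqrt n$ is not tight for any constants $a_n$.*

*(c) Suppose $\mathbb P(\xi^2>x)$ is regularly varying of index $-\alpha$, with $1<\alpha<2$, and $n\mathbb P(\xi^2>b_n)\to1$. Then $(N_n-2n/\sqrt3)/b_n$ converges in law to the $\alpha$-stable variable $Z$ with*
$$\log\mathbb Ee^{i\theta Z}=2\int_0^1\!\!\int_0^\infty\big(e^{i\theta w(x)y}-1-i\theta w(x)y\big)\frac{\alpha\,dy}{y^{\alpha+1}}\,dx,\qquad w(x)=\frac{3x^2-1}{2\sqrt3}.$$

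**Theorem 2.** *Let $\xi$ be $p$-standard for some $p>2$. Let $N_n$ be the number of real roots of $\sum_{j=0}^n\xi_jx^j/\sqrt{j!}$ or of $\sum_{j=0}^n\binom nj^{1/2}\xi_jx^j$. Then $\operatorname{Var}N_n$ is asymptotic to its Gaussian value, and $(N_n-\mathbb EN_n)/\sqrt{\operatorname{Var}N_n}\Rightarrow\mathcal N(0,1)$.*

For the next theorem, let $\mu$ be a compactly supported measure that is regular in the sense of Stahl and Totik. Assume that on a neighbourhood of $[a,b]$ it has a positive continuous density and its orthonormal polynomials $p_j$ are uniformly bounded. Every Jacobi weight qualifies when $[a,b]\subset(-1,1)$.

**Theorem 3.** *Let the $\xi_j$ be i.i.d. and $4$-standard. Let $N_n$ count the roots of $\sum_{j=1}^n\xi_j\cos jx$ in $[0,\pi]$, or of $\sum_{j=0}^n\xi_jp_j$ in $[a,b]$. Then $\operatorname{Var}N_n\ge cn$ for large $n$, and $(N_n-\mathbb EN_n)/\sqrt{\operatorname{Var}N_n}\Rightarrow\mathcal N(0,1)$.*

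This proves the conjecture of [AN] for the trigonometric, cosine, Weyl and elliptic ensembles. Its $2+\varepsilon$ version is true for the last two, and false for the first by Theorem 1(c) and convergence of types. For orthogonal polynomials we treat bulk intervals only, not the whole line.

### 1.2 The framework

Let $L\to\infty$. A *system* consists of entire functions $\phi=(\phi_1,\dots,\phi_M)$, real on $\mathbb R$, and a union $I$ of at most four intervals. The set $I$ is partitioned into at most $CL$ intervals $J$ of length in $[\frac12,1]$, called *cells*. Let $D_J$ be the disc of radius $10$ about the midpoint of $J$. Let $N(x)$ be the number of roots of $\sum x_j\phi_j$ in $I$, and put
$$K(z,w)=\sum_j\phi_j(z)\phi_j(w),\qquad\kappa_{JJ'}=\sup_{D_J\times D_{J'}}|K|.$$
With $|\cdot|$ the Euclidean norm, the system is *admissible* if:

* **(A1)** $M\le L^C$, and $N(x)\le L^C$ for all $x$.
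* **(A2)** On every $D_J$, $|\phi|\le C$ and $\max_j|\phi_j|\le C\delta$, where $\delta=L^{-12/25}$.
* **(A3)** For each $k$ and all large $L$, $|\sum_{a<k}u_a\phi^{(a)}(t)|\ge c_k|u|$ for $t\in I$ and $u\in\mathbb R^k$.
* **(A4)** $\sum_{J'}\kappa_{JJ'}\le C\log L$ for every $J$.

Cauchy's estimates transfer the bounds in (A2) and (A4) to derivatives on the cells.

An admissible system is *flat* if $M\le CL$, $N\le CL$, and $\max_j|\phi_j|\le CL^{-1/2}$ on every $D_J$. It is *localized* if there are index sets $E_J$, each meeting at most $C\log L$ others, with $\sum_{j\notin E_J}|\phi_j|^2\le L^{-10}$ on $D_J$.

**Theorem 4 (localized systems).** *Let $\xi$ be $p$-standard. Then $\sqrt{\operatorname{Var}N(\xi)}=\sqrt{\operatorname{Var}N(g)}+o(\sqrt L)$, and both are $O(L^{0.505})$. If $\operatorname{Var}N(g)\ge cL$, then $N(\xi)$ satisfies the CLT.*

For flat systems define
$$w_j=\tfrac12\mathbb E[N(g)(g_j^2-1)],\qquad Q(x)=\sum_jw_j(x_j^2-1),\qquad\sigma^2=\operatorname{Var}N(g)-2\sum_jw_j^2 .$$
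Thus $\sigma^2=\operatorname{Var}(N(g)-Q(g))$.

**Theorem 5 (flat systems).** *Fix $p_0\in(2,3]$. There is $c=c(p_0)>0$ with the following property. Let the $\xi_j$ be i.i.d. with a fixed law and $p$-standard, where $p_0\le p\le4$.*

*(i) Uniformly for $|\theta|\le L^{c-2/p}$,*
$$\mathbb Ee^{i\theta(N(\xi)-\mathbb EN(g))}=e^{-\sigma^2\theta^2/2}\,\mathbb Ee^{i\theta Q(\xi)}+o(1).$$

*(ii) If $p=4$, then $\mathbb EN(\xi)=\mathbb EN(g)+o(\sqrt L)$ and $\operatorname{Var}N(\xi)=\sigma^2+\operatorname{Var}Q(\xi)+o(L)$. If also $\sigma^2\ge c'L$ for some $c'>0$, then $N(\xi)$ satisfies the CLT.*

So the fluctuation is a universal Gaussian plus an independent, explicit sum of squares.

### 1.3 Method and credit

We write $N$ as a winding integral and smooth it. The characteristic function of a discrete random sum may have lattice peaks at high frequencies, which [DNN] exclude by Diophantine analysis. We allow the peaks, and show that the curvature of $t\mapsto\phi(t)$ makes each one short-lived in $t$ (Lemma 9). This is in the spirit of Esseen's CLT for balls [E], and uses the subadditivity familiar from Halász [H].

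For localized systems we then use finite-range dependence, as in [AN]. For flat systems we subtract $Q$ and use Lindeberg replacement. Kawada [K] uses winding, replacement and a similar quadratic statistic to compute the variance of the number of roots of a Kac polynomial in the unit disc.

We write $X\lesssim Y$ for $|X|\le C(\log L)^CY$. Constants depend only on those in the hypotheses. We fix $p_0\in(2,3]$ with $p_0\le p$.

## 2. Smoothing the root count

In this section the system is admissible, $\xi$ is $p_0$-standard, $F=\sum\xi_j\phi_j$ and $X=(F,F')$.

If $F\not\equiv0$, then $F/F'=\tan\vartheta$ for a real-analytic function $\vartheta$, the Prüfer angle. The roots of $F$ are the points where $\vartheta\in\pi\mathbb Z$, and $\vartheta'=1/k>0$ at a root of order $k$. Hence the number of distinct roots in $I$ is $W(I)+O(1)$, where
$$W(J)=\frac1\pi\int_J\vartheta'=\int_J\omega(X)\cdot X'\,dt,\qquad\omega(x)=\frac{(x_2,-x_1)}{\pi|x|^2}.$$

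The Fourier transform of $\omega$ satisfies $|\hat\omega(u)|\le C/|u|$. Fix a smooth $\rho:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$\omega_R(x)=\int\rho(|u|/R)\,\hat\omega(u)e^{iu\cdot x}du,\qquad W_R(J)=\int_J\omega_R(X)\cdot X'\,dt.$$
Then $|D^k\omega_R|\le C_kR^{k+1}$. The field $\omega$ is a rotated gradient of $\pi^{-1}\log|x|$, and $\omega_R$ is its convolution with a radial Schwartz function of integral one. Newton's theorem therefore gives
$$\omega_R(x)=q(R|x|)\,\omega(x),\qquad|1-q(r)|\le C\min(1,r^{-200}).\tag{1}$$

**Proposition 6.** *If $\log^2L\le R\le L^{1/20}$, then $\|N(\xi)-W_R(I)\|_2\lesssim\sqrt{L/R}$.*

For $v\in\mathbb R^M$ let $\psi_j=1-|\mathbb Ee^{iv_j\xi_j}|^2$ and $\psi(v)=\sum_j\psi_j$.

**Lemma 7.** *The function $\sqrt\psi$ is even and subadditive, and $\psi(v)\ge|v|^2/2$ when $\|v\|_\infty\le c$. If $P$ is a product of at most two forms $\langle y,\xi\rangle$ with $|y|\le C$, then $|\mathbb E[Pe^{i\langle v,\xi\rangle}]|\le Ce^{-\psi(v)/4}$.*

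*Proof.* With $\xi'$ an independent copy, $2\psi(v)=\sum_j\mathbb E|1-e^{iv_j(\xi_j-\xi_j')}|^2$, so Minkowski's inequality gives subadditivity. The lower bound follows from $\psi_j=v_j^2+O(|v_j|^{p_0})$.

For the last claim, expand $P$ and use
$$|\mathbb Ee^{iv_j\xi_j}|\le e^{-\psi_j/2},\qquad|\mathbb E\xi_je^{iv_j\xi_j}|\le\sqrt{\psi_j},\qquad|\mathbb E\xi_j^2e^{iv_j\xi_j}|\le1.$$
The middle bound holds because the expectation is a covariance. By Cauchy–Schwarz the total is at most $C(1+\psi)e^{-\psi/2}$. ∎

**Lemma 8.** *For each $A$ there is an event $\mathcal G$ of probability $1-O(L^{-A})$ on which, for every cell, $\max_J|F|\ge L^{-C_A}$, and both $\int_J|\vartheta'|$ and the number of roots in $J$ are at most $C_A\log L$.*

*Proof.* By Markov's inequality we may assume $|\xi|\le L^{C_A}$. Then $|F|\le CL^{C_A}$ on every $D_J$.

Let $t$ be the midpoint of $J$. Esseen's concentration inequality, Lemma 7 and (A3) give
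$$\mathbb P\big(|(F(t),\dots,F^{(k-1)}(t))|\le\delta\big)\le C_k\delta^k\int_{|u|\le c'_k/\delta}e^{-c'_k|u|^2}du\le C_k'\delta^k.$$
Take $k$ large and use a union bound. By Cauchy's estimates, $\max_{|z-t|\le1}|F|\ge c\delta$ for all cells, with the required probability. The two-constants theorem in $D_J\setminus J$ then yields $t_0\in J$ with $|F(t_0)|\ge L^{-C_A}$, after enlarging $C_A$.

The function $F\cos\alpha-F'\sin\alpha$ has modulus $|X(t_0)|\,|\sin(\vartheta(t_0)-\alpha)|$ at $t_0$. By Jensen's formula it has at most $C_A\log L-C\log|\sin(\vartheta(t_0)-\alpha)|$ roots in $J$. These include every point where $\vartheta\equiv\alpha\pmod\pi$, so integrating over $\alpha\in[0,\pi]$ bounds $\int_J|\vartheta'|$. Jensen's formula for $F$ itself bounds its number of roots. ∎

Call $J,J'$ *separated* if $\kappa_{JJ'}\le c_0$. By (A3) we can choose $c_0$ so that, for $t\in J$ and $t'\in J'$, the eight vectors $\phi^{(a)}(t),\phi^{(a)}(t')$, $0\le a\le3$, have Gram matrix at least $c\,\mathrm{Id}$. By (A4), each cell is separated from all but $O(\log L)$ cells.

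Put $v(t,u)=u_1\phi(t)+u_2\phi'(t)$, so that $u\cdot X(t)=\langle v(t,u),\xi\rangle$. Let $\mathcal A_1=\{|u|\le2\}$, and $\mathcal A_R=\{R/2\le|u|\le2R\}$ for $R>1$. Set
$$\beta(R)=R^{-1/3}(1+R\delta)^3.$$

**Lemma 9 (curvature lemma).** *For $1\le R,R'\le L$ and separated $J,J'$,*
$$\int_{J\times\mathcal A_R}\int_{J'\times\mathcal A_{R'}}e^{-\psi(v(t,u)+v(t',u'))/4}\lesssim\beta(R)\beta(R').$$
*If $\log^2L\le R=R'\le c/\delta$, the integral is $O(L^{-10})$. For every cell, $\int_{J\times\mathcal A_R}e^{-\psi(v(t,u))/4}\lesssim\beta(R)$.*

*Proof.* Call $(t,u,t',u')$ *resonant* if $V=v(t,u)+v(t',u')$ satisfies $\psi(V)\le\log^2L$. The other points contribute $O(L^{-10})$. In the range of the second claim, Lemma 7 gives $\psi(V)\ge cR^2$, so no point is resonant.

For the first claim, cut $J$ into intervals of length at most $c_1/(1+R\delta)$, and the $u$-plane into squares of side $c_1/\delta$, with $c_1$ small. Do the same for $(t',u')$. This divides the domain into $O((1+R\delta)^3(1+R'\delta)^3)$ boxes.

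Take two resonant points in one box, marking the second with tildes. By (A2), $\|\tilde V-V\|_\infty\le Cc_1$. By subadditivity, $\psi(\tilde V-V)\le4\log^2L$. Hence Lemma 7 gives
$$|\tilde V-V|\le3\log L.\tag{2}$$

Let $h=\tilde t-t$, and let $f_0,\dots,f_3$ be the successive divided differences of $\phi$ at the nodes $t,t,\tilde t,\tilde t$. Then
$$\phi(t)=f_0,\quad\phi'(t)=f_1,\quad\phi(\tilde t)=f_0+hf_1+h^2f_2,\quad\phi'(\tilde t)=f_1+2hf_2+h^2f_3.$$
Since $|f_a-\phi^{(a)}(t)/a!|\le Cc_1$, these four vectors and their four analogues on $J'$ have Gram matrix bounded below. So (2) bounds all eight coefficients of $\tilde V-V$. Those of $f_2$ and $f_3$ give
$$|h^2\tilde u_1+2h\tilde u_2|+|h^2\tilde u_2|\le C\log L.$$
Therefore $|h|^3|\tilde u|\le C\log L$, and $|\tilde t-t|\lesssim R^{-1/3}$; this is trivial for $R=1$. Likewise $|\tilde t'-t'|\lesssim R'^{-1/3}$.

If $\tilde t=t$ and $\tilde t'=t'$, then (2) gives $|\tilde u-u|+|\tilde u'-u'|\lesssim1$. By Fubini's theorem the resonant part of each box has measure $\lesssim(RR')^{-1/3}$. Summing over the boxes proves the first claim. The last claim follows in the same way, with the primed variables omitted. ∎

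Put $R_*=\delta^{-9/8}=L^{0.54}$. Then
$$\beta(R)\le C\quad(1\le R\le2R_*),\qquad\beta(R)/R\le C/R_*\quad(c/\delta\le R\le2R_*).\tag{3}$$

**Lemma 10.** *Let $d_J=\inf_J|X|$ and $1\le R\le R_*$. Then $\mathbb P(d_J\le1/R)\lesssim1/R$. For separated cells, $\mathbb P(d_J\le1/R,\ d_{J'}\le1/R)\lesssim R^{-2}$.*

*Proof.* Choose $\chi\ge0$ with $\chi\ge1$ on the disc of radius $2$, and with $\hat\chi$ bounded and supported in the unit disc. If $d_J\le1/R$, the curve $X$ either stays in the disc of radius $2/R$ or travels a distance at least $1/R$ inside it. Thus
$$\mathbf 1_{d_J\le1/R}\le CR\int_J\chi(RX)(1+|X'|)\,dt.$$
Multiply these bounds for $J$ and $J'$, and bound the product of the weights by $C(1+|X'(t)|^2+|X'(t')|^2)$. Insert $\chi(RX)=R^{-2}\int\hat\chi(u/R)e^{iu\cdot X}du$ and split the frequencies dyadically. Lemmas 7 and 9 with (3) give a bound $\lesssim R^2R^{-4}$. The one-cell bound is proved identically. ∎

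*Proof of Proposition 6.* The variables $N$ and $W_r(J)$, $r\le L$, have $L^{p_0}$ norms at most $L^C$. By Hölder's inequality, the complement of $\mathcal G$ is negligible in their second moments when $A$ is large. On $\mathcal G$, (1) gives
$$|W(J)-W_r(J)|\lesssim\min(1,(rd_J)^{-200}).\tag{4}$$

Let $\Delta_r=W_{2r}-W_r$, where $R\le r\le R_*$. By (4) and Lemma 10, $\mathbb E\Delta_r(J)^2\lesssim1/r$. The Fourier transform of $\omega_{2r}-\omega_r$ is $O(1/r)$ and is supported in $\mathcal A_r$. So for separated cells, Lemmas 7 and 9 with (3) give $|\mathbb E\Delta_r(J)\Delta_r(J')|\lesssim R_*^{-2}$. Using Cauchy–Schwarz on the remaining pairs,
$$\mathbb E\Delta_r(I)^2\lesssim L/r+L^2R_*^{-2}=L/r+L^{0.92}.$$

Choose $R_1=2^kR\in[R_*/2,R_*]$. On $\mathcal G$, (4) gives
$$|N-W_{R_1}(I)|\lesssim1+\#\{J:d_J\le L^{-0.53}\}.$$
This also accounts for multiplicities, since a multiple root forces $d_J=0$. By Lemma 10 the right side has second moment $\lesssim L^{0.94}$. Summing over $r=R,2R,\dots,R_1/2$ in $L^2$ completes the proof. ∎

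### A bounded functional

From now on $R=L^\eta$, where $\eta>0$ is sufficiently small in terms of $p_0$. We write $X\ll Y$ for $|X|\le CR^{C'}Y$, where **the exponent $C'$ depends only on $p_0$**. Put $B=R^{3/(p_0-2)}$ and
$$\Phi_j=(\phi_j,\phi_j',\phi_j''),\qquad Y_x(t)=\sum_jx_j\Phi_j(t),$$
$$\Psi_0(y)=\omega_R(y_0,y_1)\cdot(y_1,y_2),\qquad\Psi(y)=\Psi_0(y)\rho(|y|/B).$$
Then $W_R(J)=\int_J\Psi_0(Y_\xi)$. The function $\Psi$ is even, its derivatives of order at most six are $\ll1$, and
$$|\Psi_0(y)-\Psi(y)|\le CR|y|\mathbf 1_{|y|\ge B/2},\qquad|\Psi(y)|\le\frac{C|y|}{|(y_0,y_1)|}.\tag{5}$$

We also use the standard Lindeberg bound. If $\zeta$ has independent entries of mean $0$ and variance $1$, the second and third derivatives of $f$ are bounded by $H$, and $2<r\le3$, then
$$\Big|\mathbb Ef\Big(\sum\zeta_ja_j\Big)-\mathbb Ef\Big(\sum g_ja_j\Big)\Big|\le CH\sum_j|a_j|^r\,\mathbb E|\zeta_j|^r.\tag{6}$$

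## 3. Localized systems: proof of Theorem 4

Let $Y^J=\sum_{j\in E_J}\xi_j\Phi_j$, and put
$$U_J=\int_J\Psi(Y^J),\qquad V_J=\int_J(\Psi_0-\Psi)(Y^J).$$
We have $|\Psi_0(y+z)-\Psi_0(y)|\le CR^2(1+|y|)|z|$, and $Y^J$ is independent of $Y_\xi-Y^J$. Hence $\|W_R(J)-U_J-V_J\|_2\le CR^2L^{-5}$. Rosenthal's inequality gives $\|Y^J(t)\|_{p_0}\le C$, so (5) gives $\mathbb EV_J^2\le CR^2B^{2-p_0}=C/R$.

The pairs $(U_J,V_J)$ have a dependency graph of degree $O(\log L)$. With $U=\sum U_J$, Proposition 6 therefore gives
$$\operatorname{Var}(N-U)\lesssim L/R.$$
Also $|U_J|\ll1$, so $\operatorname{Var}U\ll L$. Applying (6) with $r=p_0$ to the $O(L\log L)$ nonzero covariances gives
$$\operatorname{Var}U(\xi)-\operatorname{Var}U(g)\ll L\delta^{p_0-2}.$$
For small $\eta$ these estimates prove both variance claims.

By [BR], a standardized sum of $n$ variables bounded by $H$, with dependency degree $D$ and variance $v^2$, is within Kolmogorov distance $C(nD^2H^3/v^3)^{1/2}$ of the normal law. If $\operatorname{Var}N(g)\ge cL$, this distance for $U$ is $\ll L^{-1/4}$. The CLT for $N$ follows. ∎

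## 4. Flat systems: proof of Theorem 5

Let $\gamma=\phi/|\phi|$ and $\nu=\gamma'/|\gamma'|$. The Kac–Rice formula reads $\mathbb EN(g)=\pi^{-1}\int_I|\phi\wedge\phi'|/|\phi|^2$. Differentiating in the variance of $g_j$ gives
$$w_j=\frac1{2\pi}\int_I|\gamma'|\,(\nu_j^2-\gamma_j^2)\,dt.\tag{7}$$
In particular $|w_j|\le C$ and $\sum w_j=0$. Set
$$\tau=L^{1/p},\qquad m=\tau^{4-p},\qquad s=\tau^2=\sqrt{mL},\qquad\epsilon=s/L.$$
Then $L^{-1/2}\le\epsilon\le L^{2/p_0-1}$ and $\sqrt m\le\tau$.

### Step 1. Truncation for part (i)

Let $a=\mathbb E\xi_1\mathbf 1_{|\xi_1|\le\tau}$, so that $a=o(\tau/L)$. Independently for each $j$, let $\xi_j^*=-\tau\operatorname{sgn}a$ with probability $|a|/(\tau+|a|)$, and $\xi_j^*=\xi_j\mathbf 1_{|\xi_j|\le\tau}$ otherwise. Then $\xi_j^*$ has mean zero and variance $b^2=1+O(\epsilon)$.

The vector $\hat\xi=\xi^*/b$ is $p$-standard, with entries bounded by $2\tau$. With probability $1-o(1)$ we have $\xi=b\hat\xi$. In that case $N(\xi)=N(\hat\xi)$, and $Q(\xi)=b^2Q(\hat\xi)$ because $\sum w_j=0$. Since $\|Q(\hat\xi)\|_2\le Cs$, it suffices to prove (i) for $\hat\xi$ and $|\theta|\le R^{1/4}/s$. This gives $c=\eta/4$.

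We therefore work in one of two cases: the *bounded case* $|\xi_j|\le2\tau$, for (i), or the untruncated case $p=4$, for (ii). In both, $\mathbb E\xi_j^4\le Cm$ and $\mathbb E|\xi_j|^3\le C\sqrt m$.

### Step 2. Reduction to a smooth function

Let $S(x)=\int_I\Psi(Y_x(t))\,dt$. Split each $\xi_j$ at modulus $\sqrt L$ and centre both parts, giving $Y_\xi=Y_1+Y_2$. Bernstein's inequality gives $\mathbb P(|Y_1|>x)\le Ce^{-cx}$. Expanding the fourth power gives $\mathbb E|Y_2|^4\le Cm/L=C\epsilon^2$. Hence $\mathbb E|Y_\xi|^2\mathbf 1_{|Y_\xi|\ge B/2}\le C\epsilon^2/B^2$. By (5) and Proposition 6,
$$\|N(\xi)-S(\xi)\|_2\lesssim s/\sqrt R,\qquad\|N(g)-S(g)\|_2\lesssim\sqrt{L/R}.\tag{8}$$

Define
$$\tilde w_j=\tfrac12\mathbb E[S(g)(g_j^2-1)]=\tfrac12\mathbb E\,\partial_j^2S(g),\qquad\tilde Q(x)=\sum\tilde w_j(x_j^2-1),$$
$$T=S-\mathbb ES(g)-\tilde Q,\qquad\tilde\sigma^2=\mathbb ET(g)^2.$$
Orthogonal projections contract $L^2$, so
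$$|\mathbb EN(g)-\mathbb ES(g)|+|w-\tilde w|+|\sigma-\tilde\sigma|\lesssim\sqrt{L/R}.\tag{9}$$

By (A4) and Schur's test, the map $\mu\mapsto\sum\mu_j\Phi_j$ from $\mathbb R^M$ to $L^2(I;\mathbb R^3)$ has norm $\lesssim1$, as does its adjoint. We call this *Bessel's inequality*. With flatness it gives the pointwise bounds
$$|\nabla S|\ll\sqrt L,\qquad\|\nabla^2S\|_{\rm op}\ll1,\qquad\partial_j^kS\ll L^{1-k/2}\quad(k\le4).\tag{10}$$

### Step 3. Self-averaging

Take $g$ independent of $\xi$. For $\lambda\in[0,1]$, let $\zeta_j$ equal $\xi_j$ with probability $\lambda$ and $g_j$ otherwise, independently. All estimates below are uniform in $\lambda$. Write $x^j$ for $x$ with its $j$-th entry set to zero, and $e_j$ for the $j$-th coordinate vector.

**Lemma 11.** *Let $Z(x)=\int_If_t(Y_x(t))\,dt$, where the derivatives of $f_t$ of orders $1,2,3$ are bounded by $h(t)$. Put $H=\|h\|_{L^2(I)}$. Then $\|Z(\zeta)-\mathbb EZ(g)\|_2\lesssim\sqrt m\,H$. In the bounded case, $\|Z(\zeta)-\mathbb EZ(g)\|_q\lesssim\tau H$ for each fixed $q$.*

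*Proof.* By (6) with $r=3$,
$$|\mathbb EZ(\zeta)-\mathbb EZ(g)|\le C\sqrt{m/L}\,\|h\|_1\le C\sqrt m\,H.$$
Bessel's inequality gives $|\nabla Z|\lesssim H$, and flatness gives $|\partial_j^2Z|\le CHL^{-1/2}$. Thus
$$Z(\zeta)-Z(\zeta^j)=\zeta_j\partial_jZ(\zeta^j)+O(\zeta_j^2HL^{-1/2}),\qquad\partial_jZ(\zeta^j)=\partial_jZ(\zeta)+O(|\zeta_j|HL^{-1/2}).$$
As $\zeta_j$ is independent of $\zeta^j$, the Efron–Stein inequality gives $\operatorname{Var}Z(\zeta)\lesssim mH^2$.

For higher moments we use the inequality $\|Z-\mathbb EZ\|_q\le C_q\|\sqrt V\|_q$ of [BBLM]. Here $V=\sum_j\mathbb E[(Z-Z_j')^2\mid\zeta]$, and $Z_j'$ is obtained by resampling $\zeta_j$. Taylor expansion at $\zeta$ gives
$$V\lesssim H^2\Big(m+\max_j\zeta_j^2+L^{-1}\sum_j\zeta_j^4\Big).$$
In the bounded case $\xi_j^4/L\le16m$, so the last term has $L^q$ norm $O_q(m)$ by Rosenthal's inequality. Hence $\|V\|_q\lesssim\tau^2H^2$. ∎

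Now expand in one coordinate:
$$T(\zeta^j+ye_j)=T_j+A_jy+r_j(y),\qquad T_j=T(\zeta^j),\quad A_j=\partial_jS(\zeta^j).$$
The objects $T_j,A_j,r_j(\cdot)$ are independent of $(\xi_j,g_j,\zeta_j)$, and $r_j(0)=r_j'(0)=0$.

Since $S$ is even, its odd derivatives have Gaussian mean zero. Apply Lemma 11 to $\partial_j^2S$ and $\partial_j^3S$, and move the $j$-th coordinate using (10). For deterministic $y$ this gives
$$\|r_j''(y)\|_2\ll\epsilon+|y|L^{-1/2},\qquad\|r_j'''(0)\|_2\ll\sqrt m/L,\qquad r_j''\ll1,\qquad r_j''''\ll1/L.\tag{11}$$

Let $y_j$ denote either $\xi_j$ or $g_j$, and let $\bar r_j=\mathbb E[r_j(\xi_j)-r_j(g_j)\mid\zeta^j]$. Then
$$\sum_j\mathbb EA_j^2\ll L,\qquad\|\bar r_j\|_2\ll\frac mL,\qquad\sum_j\mathbb E|A_jy_jr_j(y_j)|\ll m\sqrt L.\tag{12}$$
The first bound follows from (10), since $A_j-\partial_jS(\zeta)\ll|\zeta_j|$. For the second, expand $r_j$ to third order and use (11); the quadratic terms cancel. For the third, (11) bounds the $j$-th term by $\ll\|A_j\|_2(\epsilon\sqrt m+mL^{-1/2})$, and $\sum\|A_j\|_2\ll L$.

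For deterministic $\mu_j$ we also have
$$\mathbb E\Big|\sum_j\mu_jA_j\Big|\ll s\max_j|\mu_j|.\tag{13}$$
To see this, assume $|\mu_j|\le1$ and write $A_j=\partial_jS(\zeta)-2\tilde w_j\zeta_j-r_j'(\zeta_j)$. The first terms contribute $\ll s$, by Lemma 11 with $h\ll|\sum\mu_j\Phi_j|$ and Bessel's inequality. The second contribute $\ll\sqrt L$ by independence. The third contribute $\ll L\epsilon=s$ by (11).

Finally, in the bounded case,
$$\sum_j\mathbb E|A_j|^3\ll\tau L,\qquad\mathbb Er_j(y_j)^2\ll m\epsilon.\tag{14}$$
Indeed, Lemma 11 gives $\|A_j\|_q\le C_qR^{C'}\tau$ for every $q$. The range $|A_j|>R^{C'+1}\tau$ is thus negligible, and the first bound follows from (12). The second follows from (11) and $\tau L^{-1/2}=\sqrt\epsilon$.

### Step 4. Proof of (i)

Assume the bounded case and $|\theta|\le R^{1/4}/s$. Put
$$H=e^{i\theta(T(\zeta)+\tilde Q(\xi))},\qquad H_j=e^{i\theta(T_j+\tilde Q(\xi^j))},\qquad u_j=e^{i\theta\tilde w_j\xi_j^2}.$$
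Note that $\tilde Q$ is always evaluated at $\xi$. The function $G(\lambda)=\mathbb EH$ satisfies
$$G(1)=\mathbb Ee^{i\theta(S(\xi)-\mathbb ES(g))},\qquad G(0)=\mathbb Ee^{i\theta T(g)}\,\mathbb Ee^{i\theta\tilde Q(\xi)},$$
$$G'(\lambda)=\sum_j\mathbb E\Big[H_ju_j\big(e^{i\theta(A_j\xi_j+r_j(\xi_j))}-e^{i\theta(A_jg_j+r_j(g_j))}\big)\Big].$$
Write $u_j=1+(u_j-1)$.

For the part with $1$, use
$$e^{i\theta(Ay+r)}=e^{i\theta Ay}+i\theta r+O\big(\theta^2(|Ayr|+r^2)\big).$$
The first two moments of $\xi_j$ and $g_j$ agree. So by (12) and (14) this part is
$$\ll\frac{\sqrt m\,\tau L}{s^3}+\frac ms+\frac{m\sqrt L+Lm\epsilon}{s^2}\ll\sqrt\epsilon.$$

For the other part, use $u_j-1\ll\xi_j^2/s$ and
$$e^{i\theta(Ay+r)}=1+i\theta Ay+O(\theta^2A^2y^2+|\theta r|).$$
By (12), (14) and Cauchy–Schwarz, the error terms total $\ll mL/s^3+Lm\sqrt\epsilon/s^2\ll\sqrt\epsilon$. What remains is
$$i\theta\sum_j\mu_j\mathbb E[H_jA_j],\qquad\mu_j=\mathbb E[(u_j-1)\xi_j]\ll\sqrt m/s=L^{-1/2}.$$
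Since $H-H_j\ll(|A_j\zeta_j|+\zeta_j^2+\xi_j^2)/s$, replacing each $H_j$ by $H$ costs $\ll L^{-1/2}$ in total. After this replacement, (13) bounds the expression by $\ll L^{-1/2}$. Hence
$$G(1)-G(0)\ll\sqrt\epsilon.\tag{15}$$

For $T(g)$ we use the second-order Poincaré argument of Chatterjee [C]. Let $P_t$ be the Ornstein–Uhlenbeck semigroup and $\Gamma=\int_0^\infty e^{-t}\,\nabla T\cdot P_t\nabla T\,dt$. Gaussian integration by parts gives $\mathbb E[Tf(T)]=\mathbb E[\Gamma f'(T)]$, and in particular $\mathbb E\Gamma=\tilde\sigma^2$. By Poincaré's inequality and (10),
$$\operatorname{Var}\Gamma\le4\sup\|\nabla^2T\|_{\rm op}^2\;\mathbb E|\nabla T|^2\ll L.$$
So $\varphi(\theta)=\mathbb Ee^{i\theta T(g)}$ satisfies $\varphi'+\tilde\sigma^2\theta\varphi\ll|\theta|\sqrt L$. It follows that
$$\varphi(\theta)-e^{-\tilde\sigma^2\theta^2/2}\ll\theta^2\sqrt L\ll L^{-1/2}.$$

With (15) and $\eta$ small, this proves (i) for $S,\tilde Q,\tilde\sigma$. By (8) and (9), returning to $N,Q,\sigma$ costs $\lesssim|\theta|s/\sqrt R\le R^{-1/4}$. This proves (i).

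### Step 5. Proof of (ii)

Now $p=4$, $m=1$, $s=\sqrt L$, and $\xi$ is untruncated. We first show that, with $C$ independent of $R$,
$$|\tilde w_j|\le C,\qquad\|r_j(y)\|_2\le Cy^2\quad(y\in\mathbb R).\tag{16}$$

By (A3), $Y_g(t)$ has a uniformly nondegenerate Gaussian density. Let $\Pi_t(z)=\mathbb E\Psi(Y_g(t)+z)$. Differentiating the density and using the second bound in (5), whose singularity is integrable, we get
$$|\Pi_t(z)|+|D^2\Pi_t(z)|\le C(1+|z|).$$
As $\Pi_t$ is even, $|\Pi_t(z)-\Pi_t(0)|\le C|z|^2$ for all $z$. So the even function $\Sigma_j(y)=\mathbb ES(g+ye_j)-\mathbb ES(g)$ satisfies $|\Sigma_j(y)|\le Cy^2$, and $\tilde w_j=\Sigma_j''(0)/2$ is bounded.

Lemma 11 for $x\mapsto\partial_j^2S(x+ye_j)$, together with (10), gives
$$\|r_j''(y)+2\tilde w_j-\Sigma_j''(y)\|_2\ll L^{-1/2}$$
uniformly in $y$. Integrating twice proves (16).

Use (11) for $|y_j|\le\tau$ and (16) for $|y_j|>\tau$. This gives
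$$\mathbb Er_j(y_j)^2\le CR^{C'}L^{-1/2}+C\,\mathbb Ey_j^4\mathbf 1_{|y_j|>\tau}=o(1).\tag{17}$$
Lemma 11 for $S$, with (10), gives $\|T_j\|_2\ll\sqrt L$. Therefore (12) and (17) yield
$$\frac d{d\lambda}\mathbb ET(\zeta)=\sum_j\mathbb E\bar r_j\ll1,$$
$$\frac d{d\lambda}\mathbb ET(\zeta)^2=\sum_j\mathbb E\Big[2T_j\bar r_j+2A_j\big(\xi_jr_j(\xi_j)-g_jr_j(g_j)\big)+r_j(\xi_j)^2-r_j(g_j)^2\Big]=o(L).$$
Hence $\mathbb ET(\xi)\ll1$ and $\mathbb ET(\xi)^2=\tilde\sigma^2+o(L)$. At $\lambda=1$, (13), (16) and (17) give
$$\mathbb E[T\tilde Q]=\sum_j\tilde w_j\,\mathbb E\big[(A_j\xi_j+r_j(\xi_j))(\xi_j^2-1)\big]=o(L).$$
Thus $\operatorname{Var}S(\xi)=\tilde\sigma^2+\operatorname{Var}\tilde Q(\xi)+o(L)$.

By (8) and Lemma 11, $\sigma\ll\sqrt L$ for every small $\eta$, so $\sigma\le L^{1/2+o(1)}$. Hence (8) and (9) transfer the mean and variance formulas to $N$.

Finally, the $w_j$ are bounded and $\xi_1^2$ has finite variance. So $\mathbb Ee^{i\theta Q}=e^{-\theta^2\operatorname{Var}Q/2}+o(1)$ for $\theta=O(L^{-1/2})$, and the CLT follows from (i). ∎

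## 5. Trigonometric and orthogonal polynomials

For random signs $Q$ vanishes, so we need a lower bound on $\sigma$. Write $r(x)=\sin x/x$.

**Lemma 12.** *Suppose a flat system has $|I|\ge cL$ and $\kappa_{JJ'}\le C/(1+\operatorname{dist}(J,J'))$, where the distance may be taken on the circle obtained by joining the ends of $I$. Suppose also that*
$$K(t+z,t+w)=a_t\,r(b_t(z-w))+o(1)\tag{18}$$
*uniformly for $t\in I$ and bounded complex $z,w$, with $a_t,b_t\asymp1$. Then $\sigma^2\ge c'L$.*

Note that (18) implies (A3), because $r$ has a spectral density.

*Proof.* Let $H_4(x)=x^4-6x^2+3$ and $Z=\int_IH_4(\langle\gamma(t),g\rangle)\,dt$. Then $Z$ is orthogonal to constants and to $Q(g)$, and
$$\mathbb EZ^2=24\iint\langle\gamma(t),\gamma(t')\rangle^4\le CL.$$
Put $a=\langle\gamma(t),\gamma(t')\rangle$ and $b=\langle\gamma(t),\nu(t')\rangle$. The Kac–Rice formula and the addition formula for $H_4$ give
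$$\mathbb E\big[N(g)H_4(\langle\gamma(t),g\rangle)\big]=\frac1\pi\int_I|\gamma'(t')|\,(3a^4-6a^2b^2-b^4)\,dt'.$$
This is bounded uniformly in $t$. For $t$ far from the ends of $I$, dominated convergence shows that it tends to
$$\frac1{\pi\sqrt3}\int_{\mathbb R}(3r^4-18r^2r'^2-9r'^4)=\frac{16}{35\sqrt3}.$$
Here we used the Plancherel values $\int r^4=2\pi/3$, $\int r^2r'^2=\pi/15$ and $\int r'^4=4\pi/105$. Hence $\mathbb E[N(g)Z]\ge cL$, and $\sigma^2\ge\mathbb E[N(g)Z]^2/\mathbb EZ^2\ge c'L$. ∎

### Proof of Theorem 1

Take $L=n$, $I=[0,2\pi n)$, and the $2n$ functions $n^{-1/2}\cos(jz/n)$, $n^{-1/2}\sin(jz/n)$. Then $K(z,w)=n^{-1}\sum_j\cos(j(z-w)/n)$. Summing this geometric series shows that the system is flat and satisfies the hypotheses of Lemma 12.

We have $\mathbb EN(g)=2n/\sqrt3+O(1)$, and $\operatorname{Var}N(g)\sim c_Gn$ by [GW]. By (7), both weights at frequency $j$ equal $w(j/n)+O(1/n)$. Thus $\sum w_j^2\sim2n\int_0^1w^2=2n/15$.

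**(a)** This follows from Theorem 5(ii) and Lemma 12.

**(b)** Suppose the sequence is tight. Then $|\mathbb Ee^{i\theta N_n}|\ge3/4$ for $|\theta|\le\theta_0n^{-1/2}$, for some $\theta_0\in(0,1]$. Suppose $\mathbb E|\xi|^p<\infty$ with $p_0\le p<4$, and set $\beta=\max(1/2,\,2/p-c)$. By Theorem 5(i), $|\mathbb Ee^{i\theta Q}|\ge1/2$ for $|\theta|\le\theta_0n^{-\beta}$ and large $n$.

Let $D$ be the difference of two independent copies of $\xi^2$. It follows that $\sum_j\mathbb E(1-\cos(\theta w_jD))\le C$ for these $\theta$. A positive proportion of the $|w_j|$ are bounded below, so averaging over $\theta$ gives
$$n\,\mathbb E\min(1,D^2n^{-2\beta})\le C.$$
If $\beta=1/2$, this gives $\mathbb E\xi^4<\infty$. Otherwise it gives $\mathbb E|\xi|^{p'}<\infty$ for all $p'<2/\beta$, so we may decrease $2/p$ by $c/2$ and repeat. After finitely many steps $\beta=1/2$, which contradicts $\mathbb E\xi^4=\infty$.

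**(c)** Here $b_n=n^{1/\alpha+o(1)}$. Fix $p_0<2\alpha$, then choose $p\in[p_0,2\alpha)$ with $2/p-c<1/\alpha$. Theorem 5(i) applies at $\theta/b_n$, and $\sigma/b_n\to0$. The classical stable limit theorem gives
$$n\log\mathbb Ee^{i\theta(\xi^2-1)/b_n}\to\int_0^\infty(e^{i\theta y}-1-i\theta y)\,\alpha y^{-\alpha-1}dy,$$
locally uniformly in $\theta$. Summing over the weights in $Q$ gives the stated limit. ∎

### Proof of Theorem 3

*Cosine polynomials.* Take $\phi_j=n^{-1/2}\cos(jz/n)$, $L=n$ and $I=[\log n,\pi n-\log n]$. The kernel is
$$\frac1{2n}\sum_j\big[\cos(j(z-w)/n)+\cos(j(z+w)/n)\big].$$
So the system is flat and Lemma 12 applies. Since $|F(z)|\le|\xi|e^{|\operatorname{Im}z|}$, Jensen's formula at the points supplied by Lemma 8 shows that the two omitted intervals contain $O(\log n)$ roots with probability $1-O(n^{-3})$. They are therefore negligible in $L^2$.

*Orthogonal polynomials.* Take $\phi_j(z)=n^{-1/2}p_j(z/n)$, $L=n$ and $I=[na,nb]$. The Bernstein–Walsh inequality bounds $p_j$, $j\le n+1$, uniformly within distance $O(1/n)$ of $[a,b]$. This gives the size conditions for flatness. The Christoffel–Darboux formula then gives $|K(z,w)|\le C/(1+|z-w|)$.

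Let $\omega_\mu$ be the equilibrium density of the support of $\mu$. Totik's bulk universality theorem and Christoffel asymptotics ([T]; see also [LP]) give (18) for real $z,w$, with $a_t=\omega_\mu(t/n)/\mu'(t/n)$ and $b_t=\pi\omega_\mu(t/n)$. Vitali's theorem extends this to complex $z,w$.

In both cases Theorem 5(ii) and Lemma 12 finish the proof. ∎

## 6. Weyl and elliptic polynomials: proof of Theorem 2

Let $P$ be the polynomial and $\ell=\sqrt n$. In the Weyl case take
$$\phi_j(z)=e^{-z^2/2}z^j/\sqrt{j!},\qquad|t|\le\ell-\log n,\qquad d(t)=|t|,\qquad j_0(t)=t^2.$$
In the elliptic case substitute $x=\tan(t/\ell)$, $|t|<\pi\ell/2$, and take
$$\phi_j(z)=\tbinom nj^{1/2}\sin^j(z/\ell)\cos^{n-j}(z/\ell),\qquad d(t)=\operatorname{dist}(t,\tfrac\pi2\ell\mathbb Z),\qquad j_0(t)=n\sin^2(t/\ell).$$

**The hypotheses.** Suppose $d=d(t)\ge\ell^{1/5}$ and $|z-t|\le10$. Up to a bounded common factor, the numbers $|\phi_j(z)|^2$ are the masses of a Poisson or binomial law with mean $j_0(t)+O(d)$ and variance $\asymp d^2$. Hence $|\phi|\le C$ and $|\phi_j|\le Cd^{-1/2}$.

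For a cell with midpoint $t$, let $E_J=\{j:|j-j_0(t)|\le d\log n\}$. By Bernstein's inequality the mass outside $E_J$ is $O(e^{-c\log^2n})$. Since $|j_0'|\asymp d$, two such sets meet only if $\big||t|-|t'|\big|\le C\log n$.

The kernels are $e^{-(z-w)^2/2}+O(e^{-c\log^2n})$ and $\cos^n((z-w)/\ell)$. Both satisfy (A4). Both converge locally to $e^{-(z-w)^2/2}$, which gives (A3).

Thus $I_0=\{d\ge\ell^{24/25}\}$ carries a localized system with $L=\ell$. So does each set $\{L\le d<2L\}$ with $L=2^{-k}\ell^{24/25}\ge\ell^{1/5}$, $k\ge1$. By Theorem 4, the root counts of these dyadic sets have standard deviations summing to $O(\ell^{0.485})$.

It remains to show that the other roots are $o(\sqrt\ell)$ in $L^2$. Since $N_n\le n$, events of probability $O(n^{-3})$ may be ignored. In particular we may assume $|\xi|\le n^3$.

**The region $d\le2\ell^{1/5}$.** Consider $P(z)$ in the Weyl case and $P(z/\ell)$ in the elliptic case. Each is bounded by $|\xi|e^{|z|^2/2}$. Lemma 8, applied to the last dyadic set, provides a point of size $O(\ell^{1/5})$ where the modulus is at least $n^{-C}$. By Jensen's formula there are $O(\ell^{2/5})$ roots within distance $O(\ell^{1/5})$ of the origin. The elliptic region near $x=\infty$ is handled by reversing the coefficients.

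**The Weyl region $|x|>\ell-\log n$.** Under $z=\ell/x$, these roots become real roots of
$$P^*(z)=\sum_{k=0}^n\xi_{n-k}c_kz^k,\qquad c_k^2=\prod_{i<k}(1-i/n),$$
in $|z|\le1+2\ell^{-1}\log n$. Since $c_k\le e^{-k(k-1)/4n}$, we have $|P^*|\le e^{C\log^2n}$ on the disc $|z|\le1+4\ell^{-1}\log n$. Cover the real segment by $O(\log n)$ discs whose doubles lie in this disc and whose centres $z_0$ are real with $|z_0|\ge1/4$.

At each centre we use a lacunary argument, as in [TV]. The numbers $a_k=c_k|z_0|^k$ satisfy $a_0=1$, $a_n\le e^{-cn}$ and $a_{k+1}/a_k\ge1/(4\ell)$. So for $i=1,\dots,h=\lceil\log^2n\rceil$ there are indices $k_i$ with
$$n^{-10i-1}\le a_{k_i}\le n^{-10i}.$$
Condition on all the other coefficients. The inequalities $|\xi|\le n^3$ and $|P^*(z_0)|\le n^{-10h-3}$ confine each $\xi_{n-k_i}$ to an interval of length $1/n$ determined by the preceding ones. A $p$-standard variable lies in such an interval with probability at most $1-c$. The event thus has probability at most $(1-c)^h$. Outside these events, Jensen's formula gives $O(\log^3n)$ roots in each disc, and $O(\log^4n)$ in total.

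**Conclusion.** We have shown that $N_n$ differs from the number of roots in $I_0$ by a variable of variance $o(\ell)$, for both $\xi$ and $g$. In the Gaussian case $\operatorname{Var}N_n\sim c\ell$ with $c>0$, by [DV] for Weyl polynomials and [D] for elliptic polynomials. Theorem 4 applied to $I_0$ now gives both assertions. ∎
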